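# Stability and boundedness of minimal log discrepancies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Mustață's conjecture that minimal log discrepancies are stable under ideal-adic perturbations, for pairs of any dimension and with arbitrary singularities in characteristic zero. The required order of perturbation does not depend on the ideals. We also prove the boundedness conjecture of Mustață and Nakamura, and Shokurov's ACC conjecture for minimal log discrepancies on every fixed variety of klt type. The proofs combine Landi's semicontinuity theorem with arc spaces, quantifier elimination, and the minimal model program.

## 1. Introduction

An isolated hypersurface singularity is determined by finitely many terms of its equation [Sa]. For other singularities, the most one can hope is that finitely many terms determine the invariants one cares about. De Stefani and Smirnov [DS] studied this problem for F-singularities under the name of *$\mathfrak m$-adic stability*, and they asked what happens in characteristic zero. There, terminal, canonical, klt and log canonical (lc) singularities are all defined by inequalities on minimal log discrepancies. In this article we show that the minimal log discrepancy itself is stable.

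We work over an algebraically closed field $k$ of characteristic zero. A *pair* $(X,\Delta)$ is a normal variety with an effective $\mathbb R$-divisor such that $K_X+\Delta$ is $\mathbb R$-Cartier. An *$\mathbb R$-ideal* is a formal product $\mathfrak a=\prod\mathfrak a_j^{r_j}$ of nonzero ideals with exponents $r_j>0$. The log discrepancy of a divisor $E$ over $X$ is
$$a_E(X,\Delta,\mathfrak a)=a_E(X,\Delta)-\sum r_j\operatorname{ord}_E\mathfrak a_j .$$
For a nonempty closed subset $Z\subsetneq X$, its infimum over all $E$ with center in $Z$ is $\operatorname{mld}_Z(X,\Delta,\mathfrak a)$. A negative infimum is read as $-\infty$. Such a divisor *computes* the minimal log discrepancy if it attains the infimum or has negative log discrepancy.

**Theorem A** (see Corollary 6.3). *Fix a pair $(X,\Delta)$, a closed subset $Z$, and exponents $r_1,\dots,r_m$. There is an integer $N$ such that*
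$$\operatorname{mld}_Z\Big(X,\Delta,\prod\mathfrak a_j^{r_j}\Big)=\operatorname{mld}_Z\Big(X,\Delta,\prod\mathfrak b_j^{r_j}\Big)$$
*for all nonzero ideals satisfying $\mathfrak a_j+I_Z^N=\mathfrak b_j+I_Z^N$.*

Mustață conjectured this with $N$ allowed to depend on the $\mathfrak a_j$ (see [Ka1], [Na]). The case of minimal log discrepancy zero underlies the ACC for log canonical thresholds on smooth varieties [Ko1], [dFEM]. Kawakita treated purely log terminal (plt) triples, surfaces, and klt triples [Ka1], [Ka2], [Ka3], and Nakamura treated toric triples [Na].

Theorem A follows from our next result, which for a closed point of a klt variety is the conjecture of Mustață and Nakamura [MN, Conjecture 1.1].

**Theorem B** (see Theorem 6.2). *Fix an lc pair $(X,\Delta)$, a closed subset $Z$, and a finite set $I\subset\mathbb R_{>0}$. There is a number $\ell$ such that, for every $\mathbb R$-ideal $\mathfrak a$ with exponents in $I$, some divisor $E$ with $a_E(X,\Delta)\le\ell$ computes $\operatorname{mld}_Z(X,\Delta,\mathfrak a)$.*

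Their conjecture was proved for surfaces and for monomial ideals in [MN], and for threefolds by Kawakita [Ka4], [Ka5]. See also [CL] for related work on generalized sub-pairs. Its motivation is Shokurov's ACC conjecture which, together with lower semicontinuity, implies termination of flips [Sh]. We obtain the ACC whenever the variety is fixed.

**Theorem C** (see Corollary 6.4). *Let $X$ be a variety of klt type, and let $I\subset[0,1]$ satisfy the descending chain condition. The numbers $\operatorname{mld}_Z(X,B)$, for all $Z$ and all pairs $(X,B)$ with coefficients in $I$, satisfy the ascending chain condition.*

The proof has three parts. In Section 3 we start from Landi's recent proof of Ambro's lower semicontinuity conjecture [La], and deduce a form of Krull's principal ideal theorem for arcs on a singular cone. In Section 4 we combine it with a minimal model program to prove semicontinuity in $t$-adic families over $k((t))$. In Section 5 this gives Theorem B for ideals of bounded degree, with a bound that is *linear* in all the parameters. Linearity then lets us remove the restriction on the degree by induction on the dimension.

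Several steps have antecedents. The use of arcs goes back to [EMY], and our weights are a variant of those in [MNi] and [dFD2]. Proposition 3.2 uses twisted arcs as in [DL]. Lemma 3.3 is inspired by [Dr] and [dFD1], and the minimal model program of Section 4 by [dFKX]. Phong and Sturm [PS] also approached a stability problem one variable at a time.

## 2. Stable points and their weights

Throughout, $K\supseteq k$ is an algebraically closed field, $\mathcal O=K[[t]]$ and $F=K((t))$.

Let $Y$ be a reduced $F$-scheme of finite type and pure dimension $n$. A *point* of $Y$ will mean an element $\alpha\in Y(L((t)))$, where $L\supseteq K$ is algebraically closed. A derivation $\delta\in\operatorname{Der}_K(L)$ acts $F$-linearly on $L((t))$, coefficient by coefficient, and so gives a tangent vector $\delta\alpha$ at $\alpha$. These vectors form an $L$-subspace $\Lambda_\alpha$ of the tangent space, contained in an $L[[t]]$-lattice.

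A *form* $\omega$ on $Y$ is a formal $q$-th root of a generically nonvanishing rational section of $(\Omega^n_{Y/F})^{\otimes q}$. If $Y$ is normal and $\operatorname{div}\omega=0$, we call $\omega$ a *generator*.

**Definition 2.1.** A point $\alpha$ of the smooth locus is *stable* if $\Lambda_\alpha$ contains a lattice. Its *weight* is
$$A_\omega(\alpha)=\dim_L(\Lambda/\Lambda_\alpha)+\operatorname{ord}\omega(v_1\wedge\dots\wedge v_n),$$
where $\Lambda\supseteq\Lambda_\alpha$ is any lattice and $v_1,\dots,v_n$ is a basis of it.

A stable point lies on no subvariety of smaller dimension, so the order is finite. The weight is independent of $\Lambda$ and $L$, and is invariant under étale maps. A point that is stable over an extension of $K$ is stable over $K$, with no larger weight.

Suppose $x_1,\dots,x_n$ are étale coordinates and $x_i(\alpha)=\sum_{j\ge0}x_{ij}t^j$. Then $\Lambda_\alpha$ is the annihilator of the linear relations among the $dx_{ij}\in\Omega_{L/K}$. Hence
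$$A_{dx}(\alpha)=\sup_l\big(nl-\operatorname{trdeg}_KK(x_{ij}:j<l)\big),\tag{2.1}$$
where the terms are nondecreasing in $l$. The point is stable exactly when this supremum is finite.

A *generic series of order $\nu$* is a series $\sum_{j\ge\nu}\xi_jt^j$ whose coefficients are algebraically independent over all the data at hand.

**Lemma 2.2.**

1. *Let $Y\to W$ be smooth at $\alpha$. Let $\alpha_W$ be the image of $\alpha$, and let $K'$ be the algebraic closure of the field generated over $K$ by its coefficients. Then $\alpha$ is stable if and only if $\alpha_W$ is stable and $\alpha$ is a stable point of the fiber over $K'((t))$. For a product of forms, the two weights add.*
2. *The weight of a stable point of $\mathbb G_m^n$ for $d\log z_1\wedge\dots\wedge d\log z_n$ is nonnegative. It is zero if the $z_i$ are generic series.*

*Proof.* A derivation kills $\alpha_W$ if and only if it kills $K'$. This gives an exact sequence $0\to\Lambda_{\alpha/K'}\to\Lambda_\alpha\to\Lambda_{\alpha_W}\to0$, which proves (1). For (2), note that $\delta z_i/z_i\in L[[t]]$. ∎

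An arc on a klt $K$-variety $X$ is a point of $X_F$. We write $A(\alpha)$ for its weight with respect to a generator on $X$ near its center.

**Lemma 2.3.** *Fix a closed subset $Z\subsetneq X$ and nonzero ideals $\mathfrak a_1,\dots,\mathfrak a_m$. For each stable arc $\alpha$ centered in $Z$, there are a divisor $E$ centered in $Z$ and an integer $j\ge1$ with*
$$\operatorname{ord}_\alpha\mathfrak a_i=j\operatorname{ord}_E\mathfrak a_i\ \text{ for all } i,\qquad A(\alpha)\ge j\,a_E(X).$$
*Every such pair $(E,j)$ arises from an arc for which equality holds.*

*Proof.* Lift $\alpha$ to a log resolution of $I_Z\prod\mathfrak a_i$. Let $E_i=\{z_i=0\}$ be the components through its center, and put $\nu_i=\operatorname{ord}_\alpha z_i$. Since $\operatorname{ord}\delta z_i\ge\nu_i$, we have $A(\alpha)\ge\sum\nu_ia_{E_i}(X)$. Take $j\operatorname{ord}_E$ to be the monomial valuation with weights $\nu_i$. For the converse, let the equation of $E$ be a generic series of order $j$, and let the other coordinates be generic series of order zero. ∎

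A sequence of points is *bounded* if it is a finite union of subsequences, each lying in an affine open set on which every regular function has order bounded below along that subsequence. Boundedness can be tested on any finite affine cover, and is inherited by lifts along proper morphisms [BLR, §1.1]. Two bounded sequences in an affine chart are *asymptotic* if the differences of their coordinates tend to zero.

**Lemma 2.4.** *Let $Y$ be smooth, let $\sum E_i$ have simple normal crossings, and let $\Omega$ be a form with divisor $\sum(a_i-1)E_i$. Let $(\alpha_m)$ be a bounded sequence of stable points. Pass to a subsequence on which $\operatorname{ord}_{\alpha_m}E_i$ tends to infinity for $i$ in a set $J$, and is bounded for the other $i$.*

1. *A subsequence is asymptotic to a sequence of points of $\bigcap_{i\in J}E_i$.*
2. *Suppose $A_\Omega(\alpha_m)\le a$ for all $m$, and $a_i\ge0$ for all $i\in J$. Then for each $i\in J$ we have $a_i=0$, and a subsequence is asymptotic to stable points of $E_i$ of weight at most $a$ for $\operatorname{Res}_{E_i}\Omega$.*
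3. *Conversely, if $a_i=0$, every stable point of $E_i$ is a limit of stable points of $Y$ of the same weight.*

*Proof.* We may work in one affine chart, with étale coordinates $z_i$ that include equations of the $E_i$. Write $\Omega=\varphi\prod z_i^{a_i}\bigwedge d\log z_i$, where $a_i=1$ for the remaining coordinates and a power of $\varphi$ is a unit. By boundedness, $\operatorname{ord}\varphi(\alpha_m)$ is bounded, and Hensel's lemma applies on balls of a fixed radius. We may therefore set any of the $z_i$ with $i\in J$ equal to zero, keeping the other coordinates. This proves (1).

We have
$$A_\Omega(\alpha_m)=\operatorname{ord}\varphi(\alpha_m)+\sum a_i\operatorname{ord}z_i(\alpha_m)+A_{d\log z}(\alpha_m).$$
By Lemma 2.2, the last term is nonnegative and does not increase when a coordinate is omitted. This proves (2). For (3), replace $z_i=0$ by a generic series of large order. ∎

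### 2.1. Presburger conditions

A subset of $\mathbb Z^p$ is *Presburger* if it is definable in $(\mathbb Z,+,<)$. Such a set is a finite union of translates of finitely generated monoids [GS]. In particular, a function with Presburger graph grows at most linearly.

A *Presburger condition* on $(s,z)\in F^M\times\mathbb Z^p$ is a Boolean combination of conditions
$$g(s)=0\qquad\text{and}\qquad(\operatorname{ord}g_1(s),\dots,\operatorname{ord}g_l(s),z)\in\Pi,$$
with $g,g_i\in k[s]$ and $\Pi$ Presburger. The same condition makes sense for every $K$.

The following is a known consequence of Pas's theorem [Pa], which eliminates field quantifiers in henselian fields of residue characteristic zero that carry an angular component map.

**Theorem 2.5.** *Every first-order condition on $(s,z)$ in the language of valued fields, with constants from $k$, is equivalent to one Presburger condition for all $K$.*

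*Proof.* Treat the constants as part of $s$. Consider two henselian fields with algebraically closed residue fields of characteristic zero and value groups elementarily equivalent to $\mathbb Z$. By compactness, it suffices to show that tuples in them which satisfy the same Presburger conditions satisfy the same formulas.

The two valued fields $\mathbb Q(s)$ are isomorphic, so both fields contain a common strict henselization of $\mathbb Q(s)$. The multiplicative groups of the residue fields are divisible. Hence this common subfield has an angular component map, and that map extends to both fields. Now apply Pas's theorem and quantifier elimination for algebraically closed fields. ∎

A *family* consists of an irreducible affine $k$-variety $T$, a closed subscheme $Y\subseteq T\times\mathbb A^N$ whose generic fiber is reduced of pure dimension $n$, and a form $\omega$ on that fiber.

**Lemma 2.6.** *After shrinking $T$, the following holds for every Presburger condition $\Theta$, possibly with further parameters. The existence of a stable point $\alpha$ of $Y_s$ satisfying $\Theta(s,\alpha,z)$ and $qA_\omega(\alpha)\le c$ is a Presburger condition on $s\in T(F)$, $z$, $c$ and those parameters.*

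*Proof.* First take $\mathbb A^1$ with $\omega=dy$. A stable point has the form $y=p+t^\lambda(\xi+\cdots)$, with $p\in F$ and $\xi\notin K$. Its weight is at least $\lambda$, with equality if $y-p$ is a generic series. For $g=\sum g_j(y-p)^j\in F[y]$ we have
$$\operatorname{ord}g(y)=\min_j(\operatorname{ord}g_j+j\lambda).\tag{2.2}$$
So the condition can be expressed by quantifying over $p$ and $\lambda$, and Theorem 2.5 applies. The case of $\mathbb A^n$ follows by induction from Lemma 2.2(1).

In general, after shrinking $T$, a fiberwise dense open subset of $Y$ has an étale map $x$ to $T\times\mathbb A^n$, with $\omega^q=\varphi\,(dx)^q$ for a unit $\varphi$. It is a first-order condition on a point of $\mathbb A^n$ to have a preimage satisfying $\Theta$ at which $\varphi$ has a given order. This reduces us to $\mathbb A^n$. ∎

We also need a curve selection lemma (compare [No]). A *pointed curve* is a smooth affine $F$-curve $\Gamma$ with a function $u$ whose divisor is a single $F$-point $0$.

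**Lemma 2.7.** *Take $K=k$. Let $S_0\supseteq S_1\supseteq\cdots$ be nonempty subsets of $\mathcal O^M$ such that $s\in S_e$ is a Presburger condition on $(s,e)$. There are a pointed curve $\Gamma$ and a morphism $\Gamma\to\mathbb A_F^M$ such that, for each $e$, the images of all points $c\ne0$ close enough to $0$ satisfy the condition defining $S_e$.*

*Proof.* Choose $s_e\in S_e$, and let $W$ be a minimal closed $k$-subvariety containing $s_e$ for infinitely many $e$. Take a log resolution of $W$ and of those polynomials in the condition that do not vanish on $W$. Infinitely many $s_e$ lift to arcs centered in the same stratum.

For arcs centered in this stratum, membership in $S_e$ is a Presburger condition on $e$ and the vector $\nu$ of contact orders. Since $e$ is unbounded, the solution set contains a ray $(\nu,e)+\mathbb N(\nu',e')$ with $e'>0$. Choose étale coordinates at a closed point of the stratum. Put $z_i=t^{\nu_i}u^{\nu'_i}$ for the boundary coordinates and $z_i=0$ for the others. These equations define the required curve. ∎

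## 3. A principal ideal theorem for arcs

On a smooth variety, one equation raises the weight by at most one, by Krull's theorem. The goal of this section is to prove such a statement on a singular cone over $F$. We rely on the following theorem.

**Theorem 3.1** (Landi [La]). *For an lc pair $(X,B)$ over $K$, the function $x\mapsto\operatorname{mld}_x(X,B)$ is lower semicontinuous on closed points. In particular, it is at most $\dim X$.*

By the Lefschetz principle, the choice of $K$ does not matter. The theorem extends to $\mathbb R$-ideals by taking general members.

In this section, arcs on $K$-varieties have parameter $\tau$. Let $X\subseteq\mathbb A^N_K$ be a klt variety of dimension $n$ containing the origin $x$. Write arcs centered at $x$ as $y_i=\sum_{j\ge1}y_{ij}\tau^j$, and grade $P=K[y_{ij}]$ by $\deg y_{ij}=j$.

**Proposition 3.2.** *Let $\varphi_1,\dots,\varphi_m\in P[\varepsilon]$ be homogeneous of degrees $d_l>0$, where $\deg\varepsilon=0$. For $\varepsilon\in K$, let $\mu(\varepsilon)$ be the least weight of a stable arc centered at $x$ on which all the $\varphi_l(\cdot,\varepsilon)$ vanish. Then $\mu(0)\le\mu(\varepsilon)$ for general $\varepsilon$.*

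*Proof.* We realize $\mu$, up to a constant, as a minimal log discrepancy. Arcs of large order satisfy all the equations, so $\mu$ is bounded. Choose $R>\max d_l$, and put $\kappa=n(R-1)/2+1$. Choose an integer $M>\kappa+\sup\mu$, and put $b=RM\big(1+\sum(d_l+1)\big)$.

Let $\zeta$ be a primitive $R$-th root of unity. It acts on $X^R$ by cyclic permutation, and on $\mathbb A^b$, with coordinates $z_i$, by multiplication. Set
$$X'=(X^R\times\mathbb A^b)/\langle\zeta\rangle\ \times\ \mathbb A^1_\varepsilon ,$$
and let $x'_\varepsilon$ be the image of $(x,\dots,x,0,\varepsilon)$. Let $\Phi_l$ be obtained from $\varphi_l$ by substituting for $y_{ij}$ the function
$$Y_{ij}=\frac1R\sum_{h=0}^{R-1}\zeta^{-hj}y_i^{(h)}$$
on $X^R$. Consider the ideals
$$\mathfrak z=(z_1^R,\dots,z_b^R),\qquad\mathfrak c_l=(\Phi_l^R)+\mathfrak z^{d_l+1}$$
on $X'$. We claim that
$$\operatorname{mld}_{x'_\varepsilon}\Big(X',\prod\mathfrak c_l^M\Big)=M+\kappa+\mu(\varepsilon).\tag{3.1}$$
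The proposition follows from (3.1) and Theorem 3.1.

Let $\alpha'$ be a stable arc centered at $x'_\varepsilon$, with parameter $\sigma$, and put $j=\operatorname{ord}_{\alpha'}\mathfrak z\ge1$. Then
$$A(\alpha')-M\sum_l\operatorname{ord}_{\alpha'}\mathfrak c_l=\Big(A(\alpha')-\frac{jb}R\Big)+jM+M\sum_l\big(j(d_l+1)-\operatorname{ord}_{\alpha'}\mathfrak c_l\big).\tag{3.2}$$
The quotient map is étale in codimension one, so $(X',\mathfrak z^{b/R})$ is lc. Thus every term on the right is nonnegative. In particular, (3.2) is at least $2M$ unless $j=1$ and $\operatorname{ord}_{\alpha'}\mathfrak c_l=d_l+1$ for all $l$.

Suppose $j=1$, and put $\tau^R=\sigma$. Then $\alpha'$ lifts to an equivariant arc
$$\big((\alpha(\zeta^h\tau))_h,\ \tau\tilde z(\sigma),\ \varepsilon(\sigma)\big),$$
where $\alpha$ is an arc of $X$ centered at $x$. Along this lift $Y_{ij}=y_{ij}\tau^j+O(\tau^{j+R})$, and so
$$\Phi_l=\varphi_l(\alpha,\varepsilon)\tau^{d_l}+O(\tau^{d_l+R}).$$
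Hence $\operatorname{ord}_{\alpha'}\mathfrak c_l=d_l+1$ if and only if $\varphi_l(\alpha,\varepsilon)=0$.

The tangent space at $\alpha'$ is $T_\alpha\oplus\tau L((\sigma))^b\oplus L((\sigma))$, and
$$\Lambda_{\alpha'}\subseteq\Lambda_\alpha\oplus\tau L[[\sigma]]^b\oplus\sigma L[[\sigma]].$$
Equality holds when $\tilde z$ and $\varepsilon(\sigma)-\varepsilon$ are generic. If $v_1,\dots,v_n$ is a basis of an $L[[\tau]]$-lattice in $T_\alpha$, then the $\tau^hv_i$ with $0\le h<R$ form an $L[[\sigma]]$-basis. By the Vandermonde formula, the product form on $X^R$ has $\sigma$-order $\operatorname{ord}_\tau\omega(v_1\wedge\dots\wedge v_n)+n(R-1)/2$ on this basis. Therefore
$$A(\alpha')\ge A(\alpha)+\kappa+b/R,$$
and every stable $\alpha$ occurs with equality. Since $M+\kappa+\mu(\varepsilon)<2M$, Lemma 2.3 gives (3.1). ∎

Next we show that weights do not drop under specialization. We use Reguera's curve selection lemma [Re, Corollary 4.8] in the following form. Suppose a stable point $\beta$ of the arc scheme is a specialization of $\beta'\ne\beta$. Then there is a morphism from some $\operatorname{Spec}L[[\varepsilon]]$ to the closure of $\beta'$ that sends the closed point, but not the generic point, to $\beta$. Our stable arcs have finite jet codimension by (2.1), so they are stable in Reguera's sense [dFD2, §10].

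**Lemma 3.3.** *Suppose $X$ has canonical singularities. If a stable arc $\beta$ is a specialization of an arc $\beta'$, then $\beta'$ is stable and $A(\beta')\le A(\beta)$.*

*Proof.* We may assume that $X$ has a generator $\omega$. Choose a finite map $\pi:X\to\mathbb A^n$, and consider the regular function $J=(\pi^*dx)^q/\omega^q$. Let $\operatorname{cd}(\gamma)$ denote the quantity (2.1) for the arc $\pi\gamma$. Then
$$A(\gamma)=\operatorname{cd}(\gamma)-\operatorname{ord}_\gamma J/q.\tag{3.3}$$

By (2.1) we have $\operatorname{cd}(\beta')\le\operatorname{cd}(\beta)$, so $\beta'$ is stable. Equality forces $\pi\beta=\pi\beta'$. It then forces $\beta=\beta'$, because both residue fields are algebraic over that of $\pi\beta$. Chains of specializations from $\beta'$ to $\beta$ therefore have bounded length, and we may assume that no point lies strictly between the two. Curve selection now gives $\gamma\in X(L[[\varepsilon,\tau]])$ with special arc $\beta$ and generic arc $\beta'$.

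By Weierstrass preparation, $J(\gamma)$ is a unit times $\tau^oQ$. Here $o=\operatorname{ord}_{\beta'}J$, and $Q\in L[[\varepsilon]][\tau]$ is distinguished of degree $d=\operatorname{ord}_\beta J-o$, with $Q(0)\ne0$.

Let $\rho$ be a root of $Q$ of multiplicity $d_\rho$. Expanding $\gamma$ at $\tau=\rho$ gives an arc $\gamma_\rho$ on which $J$ has order $d_\rho$. If this arc is stable, then $A(\gamma_\rho)\ge1$ by Lemma 2.3, since $X$ is canonical. So in all cases $\operatorname{cd}(\gamma_\rho)\ge1+d_\rho/q$.

For $l\gg0$, divide the coordinates of $\pi\gamma$ by $(\tau Q)^l$. By the Chinese remainder theorem, the remainders are determined by $\pi\beta'$ modulo $\tau^l$, by the roots $\rho$, and by the arcs $\pi\gamma_\rho$ modulo $(\tau-\rho)^{ld_\rho}$. Their coefficients thus have transcendence degree over $K$ at most
$$nl-\operatorname{cd}(\beta')+\sum_\rho\big(1+nld_\rho-1-d_\rho/q\big)=nl(1+d)-\operatorname{cd}(\beta')-d/q.$$
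Modulo $\varepsilon$, the remainders become $\pi\beta$ modulo $\tau^{l(1+d)}$. Transcendence degree cannot increase under specialization, so $\operatorname{cd}(\beta)\ge\operatorname{cd}(\beta')+d/q$. Now apply (3.3). ∎

A *cone* is a normal affine $F$-variety with an $\mathbb N$-graded coordinate ring whose degree zero part is $F$.

**Theorem 3.4.** *Let $V$ be a cone with canonical singularities and a homogeneous generator $\omega$. Let $u,f_1,\dots,f_m$ be homogeneous functions of positive degree. Suppose a stable point $\alpha$ satisfies*
$$A_\omega\le c,\qquad\operatorname{ord}u\ge e,\qquad\operatorname{ord}f_j\ge e_j\ \text{ for all } j .$$
*Then some stable point satisfies*
$$A_\omega\le c+1,\qquad\operatorname{ord}u\ge e+1,\qquad\operatorname{ord}f_j\ge e_j\ \text{ for all } j .$$

A direct application of Proposition 3.2 to a model of $V$ may produce an arc that is ramified over $t$. The grading of $V$ will let us exclude this.

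*Proof.* **Step 1: a model.** Spread the data out over a smooth $K$-variety $T$, so that $V$ is the fiber at a point $s\in T(F)$ lying over the generic point. After shrinking $T$, all fibers are canonical cones. By Lemma 2.6, we may also assume that the hypothesis and the conclusion are Presburger conditions on $s$. Points algebraic over $K(t)$ are dense in $T(F)$. So we may assume that the data are defined over the function field of a smooth $K$-curve $C$, on which $t$ is a local parameter at a point $0$.

Take a normal $\mathbb G_m$-equivariant model of $V$ over $C$, and pass to its relative canonical model [BCHM]. This model is again equivariant, and its generic fiber is still $V$. The vertex extends to a section, whose point $x$ over $0$ is fixed. By Sumihiro's theorem, $x$ has an invariant affine neighborhood $X$, and we may assume that $X$ has a homogeneous generator.

The generic fiber of $X$ is an invariant open subset of $V$ containing the vertex, so it is $V$. Thus $X$ is canonical and $\mathbb N$-graded. After rescaling by elements of $K(C)$, we may assume that its generator is $\omega\wedge dt$. We may also choose homogeneous coordinates $y_i$ on $X$, of degrees $w_i\ge0$, that vanish at $x$ and include $t$, $u$ and the $f_j$.

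Acting by a power of $t\in\mathbb G_m(F)$ only shifts $c$, $e$ and the $e_j$. So we may assume that $e\ge1$ and that $\alpha$ is centered at $x$. Substitute for $t$ a generic series $t_1\tau+t_2\tau^2+\cdots$. By Lemma 2.2(1), this gives a stable arc $\tilde\alpha$ of $X$ with $A(\tilde\alpha)\le c+1$. Conversely, a stable arc $\beta$ centered at $x$ with $t_1\ne0$ gives a stable point of $V$ of weight at most $A(\beta)-1$.

Let $\mathfrak j\subset P$ define the arcs of $X$ centered at $x$ with $\operatorname{ord}u\ge e$ and $\operatorname{ord}f_j\ge e_j$. Let $u_e\in P$ be the coefficient of $\tau^e$ in $u$. We need a stable arc in $V(\mathfrak j,u_e)$ with $t_1\ne0$ and weight at most $c+2$. Suppose there is none.

**Step 2: removing the ramified arcs.** Give $y_{ij}$ the bidegree $(j,w_i)$. The ideal $\mathfrak g=(\mathfrak j,u_e):t_1^\infty$ is bihomogeneous, and it is proper because of the vertex section. Every point of $V(\mathfrak g)$ is a specialization of a point of $V(\mathfrak j,u_e)$ with $t_1\ne0$. By Lemma 3.3, $V(\mathfrak g)$ contains no stable arc of weight at most $c+2$.

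Let $g_1,g_2,\dots$ be bihomogeneous generators of $\mathfrak g$. We claim that, for some $l$,
$$V(\mathfrak j,u_e,g_1,\dots,g_l)\ \text{ contains no stable arc of weight at most } c+2.\tag{3.4}$$
Otherwise, choose such an arc $\beta_l$ for each $l$. Since $X$ is klt, Lemma 2.3 bounds $\operatorname{ord}_{\beta_l}J$ in (3.3). Hence $\operatorname{cd}(\beta_l)$ is bounded too, and we may assume both are constant. Form the coefficientwise limit of the $\beta_l$ in an ultraproduct of their coefficient fields. Algebraic independence over $K$ passes to this limit. By (2.1) and (3.3), the limit is a stable arc in $V(\mathfrak g)$ of weight at most $c+2$. This contradiction proves the claim.

Choose $b$ and bihomogeneous elements $h_i$, of the appropriate bidegrees, with
$$t_1^bg_i\equiv u_eh_i\pmod{\mathfrak j}\qquad(1\le i\le l).$$
Then $\tilde\alpha$, together with the value $z=u_e/t_1^b$, satisfies
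$$u_e=zt_1^b,\qquad g_i=zh_i\quad(1\le i\le l).\tag{3.5}$$
These equations are bihomogeneous if $z$ has bidegree $(e-b,\deg u)$.

**Step 3: changing the grading.** Choose $p$ so that $d=e-b+p\deg u$ is positive. Acting by $\tau^p$ identifies the arcs centered at $x$ with those satisfying $\operatorname{ord}y_i>pw_i$ for all $i$. It increases all weights by a constant $\kappa$, and it turns $y_{ij}$ into a coefficient of degree $j+pw_i$.

Apply Proposition 3.2 to $X\times\mathbb A^1$ at $(x,0)$. We use the equations saying that an arc has the form $(\tau^p\cdot\beta,\ \sum_{j\ge1}v_j\tau^j)$, where $\beta$ satisfies the order conditions defining $\mathfrak j$, and satisfies (3.5) with $z=\varepsilon v_d$. These are finitely many homogeneous equations of positive degree.

For $\varepsilon\ne0$, take $\beta=\tilde\alpha$, solve for $v_d$, and take the other $v_j$ generic. This gives $\mu(\varepsilon)\le(c+1)+\kappa+2$. For $\varepsilon=0$, statement (3.4) gives $\mu(0)>(c+2)+\kappa+1$. This contradicts Proposition 3.2. ∎

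## 4. Semicontinuity in $t$-adic families

We first use Theorem 3.4 to move a stable point onto a divisor without increasing its weight.

**Lemma 4.1.** *Let $V$ be a cone and $S\neq0$ an invariant reduced divisor. Assume that $K_V$ and $S$ are $\mathbb Q$-Cartier and that $(V,S)$ is plt. Let $\Omega$ be a homogeneous form with divisor $-(S+\Delta)$, where $\Delta\ge0$ has no component in common with $S$. If $V$ has a stable point $\alpha$ of weight at most $a$ for $\Omega$, then $S$ has one for $\operatorname{Res}_S\Omega$.*

*Proof.* For suitable $q$, write $qS=\operatorname{div}g$ and $q\Delta=\operatorname{div}f$ with $g,f$ homogeneous. Then $\omega=(gf)^{1/q}\Omega$ is a generator.

Let $\omega_0$ be a homogeneous rational differential form of top degree. After multiplication by powers of $t$, the functions $g$ and $\omega^q/\omega_0^q$ have $q$-th roots at $\alpha$. Let $\tilde V$ be the normalization of $V$ in the subfield of $L((t))$ obtained by adjoining these roots. The divisors of both functions are divisible by $q$, so $\tilde V\to V$ is étale in codimension one. Thus $\tilde V$ is klt with Cartier canonical divisor, hence canonical. It is a cone, after rescaling degrees, and $\alpha$ lifts to it.

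Apply Theorem 3.4 repeatedly on $\tilde V$. Take for $u$ the root of $g$. Take for the $f_j$ a set of homogeneous coordinates, together with $f$ if it is nonconstant. Projecting to $V$, we obtain a bounded sequence of stable points with
$$A_\omega(\alpha_m)\le A_\omega(\alpha)+m,\qquad\operatorname{ord}g(\alpha_m)\ge\operatorname{ord}g(\alpha)+qm,\qquad\operatorname{ord}f(\alpha_m)\ge\operatorname{ord}f(\alpha).$$
Their weights are at most $a$ for $\Omega$, and are bounded above for $\omega/g^{1/q}$.

Now apply Lemma 2.4 on a log resolution. The set $J$ is nonempty, since $\operatorname{ord}g(\alpha_m)\to\infty$. As $(V,S)$ is plt, part (2) for $\omega/g^{1/q}$ shows that $J$ consists of strict transforms of components of $S$. Part (2) for $\Omega$ finishes the proof. ∎

Below we use the minimal model program over $F$. The results we quote hold over any field of characteristic zero, by working Galois-equivariantly.

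**Theorem 4.2.** *Let $(\Gamma,u)$ be a pointed curve. Let $Y\subseteq\Gamma\times\mathbb A^N$ be closed and flat over $\Gamma$, with klt fibers of pure positive dimension and a relative generator $\omega$. Let $f$ be a regular function on $Y$, let $r\in\mathbb Q_{>0}$, and let $B\subset\mathbb A^N$ be a product of balls.*

*Suppose $\alpha_m$ are stable points of $Y$ in $B$, whose images in $\Gamma$ tend to $0$, and*
$$A_{\omega\wedge du/u}(\alpha_m)-r\operatorname{ord}f(\alpha_m)\le a.$$
*Then the fiber $Y_0$ has a stable point $\alpha$ in $B$ with $A_\omega(\alpha)-r\operatorname{ord}f(\alpha)\le a$.*

*Proof.* The scheme $Y$ is normal, and we may assume it is connected.

**Step 1: the non-lc case.** Suppose $(Y_0,f^r)$ is not lc at some point $p$ of $Y_0$ in $B$. This includes the case where $f$ vanishes on $Y_0$ near $p$. Enlarging $K$, we may assume that $p$ is an $F$-point.

For $l\gg0$, the ideal $(f)+\mathfrak m_p^l$ has log canonical threshold less than $r$. This threshold is computed by the exceptional divisor $E$ of a plt blow-up of $p$ [LX, Proposition 2.10]. The variety $E$ is normal, geometrically connected and of Fano type, so it is rationally connected [Zh]. A resolution of $E$ therefore has an $F$-point ([GHS], [CT, Théorème 7.5]), and $F$-points are dense by Hensel's lemma.

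Choose étale coordinates at a general $F$-point of $E$. Let the equation of $E$ be a generic series of order $j$, and let the other coordinates be generic series of a fixed large order. As $j\to\infty$, these stable points tend to $p$, and
$$A_\omega-r\operatorname{ord}f\le j\big(a_E(Y_0)-r\operatorname{ord}_Ef\big)+O(1)\longrightarrow-\infty.$$
So the theorem holds in this case.

We may now assume that $(Y_0,f^r)$ is lc at all its points in $B$. By inversion of adjunction [Ko2, Theorem 4.9], the pair $(Y,Y_0+r\operatorname{div}f)$ is lc near these points, and $(Y,Y_0)$ is plt.

**Step 2: passing to an lc place.** Apply Lemma 2.4 to the $\alpha_m$ on a log resolution of $Y$. The set $J$ contains a component of $\operatorname{div}u$. By part (1), the divisors in $J$ pass over a common point of $Y_0$ in $B$. Hence $f\neq0$, and these divisors have nonnegative log discrepancy for $(Y,Y_0+r\operatorname{div}f)$. Put
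$$\Omega=f^{-r}\omega\wedge du/u .$$

Call a divisor $E$ over $Y$ *good* if the following three conditions hold:

- $\Omega$ has a simple pole along $E$;
- $\operatorname{ord}_Eu>0$;
- $E$ has a stable point over $B$ of weight at most $a$ for $\operatorname{Res}_E\Omega$.

By Lemma 2.4(2), a good divisor exists. We must show that some component of $Y_0$ is good.

Replace $Y$ by the open set on which the pair is lc. Take a $\mathbb Q$-factorial dlt modification on which a good divisor appears [Ko2, §1.4]. Let $D$ be the sum of its exceptional divisors and the strict transform of $Y_0$. Since $(Y,Y_0)$ is plt, the log canonical divisor with boundary $D$ is equivalent over $Y$ to a positive combination of all the exceptional divisors. So its minimal model program with scaling over $Y$ terminates, and contracts exactly these divisors [Bi, Theorem 1.8].

It therefore suffices to prove the following: *when a good divisor $E$ is contracted, another divisor on the same model $Y'$ is good.*

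**Step 3: one contraction.** Let $R$ be a general contracted curve in $E$. We have $E\cdot R<0$ and $(\operatorname{div}u)\cdot R=0$. So some other component $E'$ of $\operatorname{div}u$ has $E'\cdot R>0$. Moreover,
$$(K_{Y'}+E+E')\cdot R\le(K_{Y'}+D)\cdot R<0 .$$
Let $E\to W$ be the Stein factorization of the contraction restricted to $E$, and let $\Phi$ be its generic fiber. Put $S=E\cap E'$. By dlt adjunction, $(\Phi,\operatorname{Diff}(0)+S|_\Phi)$ is plt. Both $S|_\Phi$ and $-(K_\Phi+\operatorname{Diff}(0)+S|_\Phi)$ are $\mathbb Q$-linearly equivalent to positive multiples of the ample $\mathbb Q$-divisor $H=-E|_\Phi$.

Consider the cone
$$V=\operatorname{Spec}\bigoplus_{j\ge0}H^0(\Phi,\lfloor jH\rfloor)$$
over $F(W)$, and let $S_V$ be the cone over $S|_\Phi$. The denominators of $H$ are exactly those of $\operatorname{Diff}(0)$. By the standard description of such cones ([Ko3], [LX, §2.4]), the divisors $K_V$ and $S_V$ are $\mathbb Q$-Cartier, and $(V,S_V)$ is plt.

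Write $\operatorname{Res}_E\Omega=\Omega_W\wedge\Omega_\Phi$, and put $\Omega_V=\Omega_\Phi\wedge d\log v$, where $v$ is a homogeneous rational function of degree one. On $Y'$, the divisor $-\operatorname{div}\Omega$ is an effective lc boundary containing $E+E'$. By adjunction, $\operatorname{div}\Omega_V=-(S_V+\Delta)$ with $\Delta$ as in Lemma 4.1.

Let $\alpha$ be a point showing that $E$ is good, and let $\alpha_W$ be its image in $W$. Extend scalars along $\alpha_W$ as in Lemma 2.2(1). Lift $\alpha$ to $V$ by taking $v$ to be a generic series. This lift has weight at most $a-A_{\Omega_W}(\alpha_W)$. By Lemma 4.1, $S_V$ has a stable point satisfying the same bound.

By Lemma 2.2, the image of this point in $S$ is a stable point over $K$. It lies over $\alpha_W$, hence over $B$, and it has weight at most $a$ for
$$\operatorname{Res}_S\operatorname{Res}_E\Omega=\pm\operatorname{Res}_S\operatorname{Res}_{E'}\Omega .$$
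Lemma 2.4(3), applied to the divisor $S\subset E'$, now shows that $E'$ is good. ∎

## 5. Linear bounds

Fix a family $(Y\to T,\omega)$ whose generic fiber is klt, with $\omega$ a generator. Fix also a rational number $0<r\le1$.

**Definition 5.1.** Let $s\in T(\mathcal O)$, let $\mathfrak a\subseteq\mathcal O[y_1,\dots,y_N]$ be an ideal, and let $a\in\mathbb R$. Let $B$ be the ball $\{y\equiv p\bmod t^\lambda\}$, where $p\in\mathcal O^N$ and $\lambda\ge0$. A *witness* for these data is a stable point $\alpha$ of $Y_s$ in $B$, together with an integer $e\geq 0$, such that
$$\operatorname{ord}\mathfrak a(\alpha)\ge e\qquad\text{and}\qquad A_\omega(\alpha)-re\le a .$$

The following is the main technical result of the article.

**Theorem 5.2.** *There are a nonzero function $g\in k[T]$ and a constant $C$ with the following property. For all $K,s,\mathfrak a,B,a$ with $g(s)\ne0$, if a witness exists, then one exists with*
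$$e\le C\big(1+|a|+\lambda+\operatorname{ord}g(s)\big).$$

We first allow the constant to depend on the degree of $\mathfrak a$.

**Lemma 5.3.** *For each $D$, Theorem 5.2 holds for the ideals generated in degree at most $D$.*

*Proof.* Choose $g$ so that Lemma 2.6 applies over $\{g\ne0\}$, and so that the family is flat there, with klt fibers and with $\omega$ a relative generator. Since $\mathcal O$ is a principal ideal domain, $\mathfrak a$ has generators $f_1,\dots,f_m$ of degree at most $D$, where $m=\binom{N+D}N$.

We first reduce to one equation. Replace $Y$ by $Y\times\mathbb A^m$, the form by $\omega\wedge dx$, the ball by its product with the unit ball, and $\mathfrak a$ by $f=\sum x_jf_j$. This does not change the least $e$ of a witness. In one direction, take $x$ generic. In the other, let $((\alpha,x),e)$ be a witness for $f$, and put $o=\operatorname{ord}\mathfrak a(\alpha)$. If $e>o$, then $x$ has weight at least $e-o$ in the fiber over $\alpha$, because $\sum f_j(\alpha)\,\delta x_j$ has order at least $e$. Since $r\le1$, the pair $(\alpha,\min(e,o))$ is a witness for $\mathfrak a$.

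Let $\tilde s$ consist of $s$, $p$ and the coefficients of the $f_j$. We may take $a\in\frac1q\mathbb Z$ for a fixed $q$. By Lemma 2.6, the existence of a witness with a given $e$ is a Presburger condition on $(\tilde s,qa,\lambda,e)$.

Let $e(a,\lambda,h)$ be the supremum of the least $e$, taken over all $\tilde s$ that have a witness and satisfy $\operatorname{ord}g(s)\le h$. Set it equal to zero if there are none. By Theorem 2.5, this function is independent of $K$ and has Presburger graph. It therefore suffices to show that it is finite.

Suppose not, and take $K=k$. Let $S_e$ be the set of those $\tilde s$ for which the least value exceeds $e$. Lemma 2.7 gives a pointed curve $\Gamma$ in the parameter space. By continuity, $\operatorname{ord}g\le h$ at $0$, and the ball is constant near $0$. After shrinking $\Gamma$, the pulled-back family is as in Theorem 4.2.

Let $u$ be a generic series of large order, and choose a witness in the corresponding fiber. By Lemma 2.2, these witnesses give stable points satisfying the hypothesis of Theorem 4.2. Hence the fiber over $0$ has a witness $(\alpha,e_0)$.

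The family is smooth at $\alpha$. By Hensel's lemma, $\alpha$ extends to all nearby fibers, with the same values of the relative étale coordinates. These extensions have the same weight, and $f$ has order at least $e_0$ on them. So nearby parameters do not lie in $S_{e_0}$, which contradicts the choice of $\Gamma$. ∎

*Proof of Theorem 5.2.* We use induction on the fiber dimension $n$. Note that a witness for an ideal containing $\mathfrak a$ is also a witness for $\mathfrak a$.

If $n=0$, a witness is an $F$-point $\alpha$. It is also a witness for $\mathfrak a+(y-\alpha)$, so Lemma 5.3 applies with $D=1$.

Let $n\ge1$. Each coordinate $y_i$ gives a family $Y\to T\times\mathbb A^1$. Its generic fiber is empty or klt of dimension $n-1$, with generator $\omega/dy_i$. Induction gives nonzero polynomials $g_i\in k[T][y_i]$ for these families, and we may assume that Lemma 2.6 applies where $g_i\neq0$. Take $g$ divisible by their leading coefficients, and put
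$$h=1+|a|+\lambda+\operatorname{ord}g(s).$$

Let $(\alpha,e)$ be a witness. Let $\lambda'\ge\lambda$ be the first index at which some coordinate $y_i(\alpha)$ has a coefficient outside $K$. Let $p'\in K[t]^N$ be the truncation of $\alpha$ below that index, and let $B'\subseteq B$ be the ball $\{y\equiv p'\bmod t^{\lambda'}\}$.

The point $y_i(\alpha)$ of $\mathbb A^1$ has weight at least $\lambda'$. So the fiber over it has a witness in $B'$ for the bound $a-\lambda'$. By Lemma 2.6 and (2.2), the same holds for the fiber over $\eta$, where $\eta-p'_i$ is a generic series of order $\lambda'$. Formula (2.2) also gives
$$\operatorname{ord}g_i(s,\eta)\le\operatorname{ord}g(s)+\lambda'\deg g_i.$$
By induction, this fiber has a witness $(\alpha',e')$ in $B'$ for the bound $a-\lambda'$, with
$$e'\le C_1(h+\lambda').$$
Here $C_1$ is an integer depending only on the family and on $r$. Since $\eta$ has weight exactly $\lambda'$, the pair $(\alpha',e')$ is a witness for the original data.

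If $\lambda'\le h$, then $e'\le2C_1h$ and we are done. Otherwise $e'\le D\lambda'$, where $D=2C_1$. In that case $(\alpha',e')$ is a witness for
$$\mathfrak b=\mathfrak a+(y-p')^D ,$$
an ideal generated in degree at most $D$. Apply Lemma 5.3 to $\mathfrak b$ and the *original* ball $B$. After enlarging $g$ and $C$, this gives a witness of the required size for $\mathfrak b$, and hence for $\mathfrak a$. ∎

## 6. Stability of minimal log discrepancies

We now return to varieties over $k$, beginning with rational exponents.

**Proposition 6.1.** *Let $\mathcal X\to T_0$ be a flat family of affine klt varieties of dimension $n$, with a relative generator. Let $\mathcal Z\subset\mathcal X$ be closed and nowhere dense in the fibers. Fix rational exponents $r_j$. There is a number $\ell$ such that, on each closed fiber $(X,Z)$ with $Z\neq\emptyset$, every $\operatorname{mld}_Z(X,\prod\mathfrak a_j^{r_j})$ is computed by a divisor $E$ with $a_E(X)\le\ell$.*

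*Proof.* Clearing denominators, we may consider a single ideal $\mathfrak a$ with exponent $r=1/q$. By Noetherian induction, it suffices to treat a dense open subset of an irreducible affine base $T_0$.

Let $h_1,\dots,h_l$ define $\mathcal Z$. Consider the family over $T_0\times\mathbb A^1_v$ given by the equations $h_i=vw_i$ in $\mathcal X\times\mathbb A^1_v\times\mathbb A^l_w$. At the parameter $(t_0,t)$, its points in the unit ball are the arcs of $X$ centered in $Z$. For $t_0$ in a dense open set, the function $g$ of Theorem 5.2 satisfies $\operatorname{ord}g(t_0,t)\le\deg_vg$.

Let $a=\operatorname{mld}_Z(X,\mathfrak a^r)\in[0,n]$ if this is finite, and let $a=-1$ otherwise. Lemma 2.3 provides a witness. Theorem 5.2 then provides one with bounded $e$, and so with bounded weight $A(\alpha)\le a+re$. The divisor that Lemma 2.3 attaches to this arc has the required properties. ∎

For real exponents we use two known facts about pairs of a fixed dimension and a fixed vector $r\in\mathbb R^m_{>0}$. Both pass from divisors to ideals by taking general members. We write $\mathfrak a^r=\prod\mathfrak a_j^{r_j}$.

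- **(a)** There is $\epsilon>0$ such that, if $(X,\mathfrak a^{(1-\epsilon)r})$ is lc at a point, then so is $(X,\mathfrak a^r)$. This follows from the ACC for log canonical thresholds [HMX].
- **(b)** Let $V_r$ be the smallest rational affine subspace containing $r$. There is a neighborhood $U$ of $r$ in $V_r$ such that, if $(X,\mathfrak a^r)$ is lc at a point, then so is $(X,\mathfrak a^\rho)$ for every $\rho\in U$ [HLS, Theorem 5.6].

**Theorem 6.2.** *Theorem B holds. Moreover, one number $\ell$ works for all closed points $Z=\{x\}$ of $X$.*

*Proof.* We may assume $X$ is affine. Take a $\mathbb Q$-factorial dlt modification $(X',\Delta')$ of $(X,\Delta)$. Then $X'$ is klt, and $\Delta'$ can be regarded as a fixed $\mathbb R$-ideal. Also $a_E(X,\Delta)\le a_E(X')$ for every $E$.

Replace $Z$ by its preimage, and cover $X'$ by finitely many affine open sets with generators. The preimages of the closed points of $X$ form a family. So we may assume that $\Delta=0$ and that $(X,Z)$ is as in Proposition 6.1. Collecting factors with equal exponents, we may fix $r$.

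Suppose $(X,\mathfrak a^r)$ is not lc along $Z$. Choose a rational vector $r'$ with $(1-\epsilon)r\le r'\le r$, and apply (a) and Proposition 6.1 to $r'$.

Now suppose it is lc along $Z$. Choose a rational simplex in $U$, of dimension $\dim V_r$, that has $r$ in its interior. Fix a compact neighborhood $U'$ of $r$ in that interior. For $E$ centered in $Z$, the affine function $\rho\mapsto a_E(X,\mathfrak a^\rho)$ is nonnegative on the simplex, and its values at the vertices have bounded denominators.

If $E$ computes the minimal log discrepancy for some $\rho\in U'$, these values are also bounded above. So the functions arising in this way lie in a finite set that does not depend on $\mathfrak a$ or $Z$. Distinct rational affine functions on $V_r$ take distinct values at $r$. Hence there is a rational point $r'\in U'$ at which the functions in this finite set are ordered as they are at $r$. Every divisor that computes the minimal log discrepancy for $r'$ then computes it for $r$. Apply Proposition 6.1 to $r'$. ∎

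**Corollary 6.3.** *Theorem A holds.*

*Proof.* If $(X,\Delta)$ is not lc along $Z$, both sides are $-\infty$. Otherwise, shrink $X$ so that it is lc, and take $N>\ell/\min r_j$.

Let $E$ compute the minimal log discrepancy for $\mathfrak a$, with $a_E(X,\Delta)\le\ell$. Since $\operatorname{ord}_EI_Z\ge1$, we have
$$\min(\operatorname{ord}_E\mathfrak a_j,N)=\min(\operatorname{ord}_E\mathfrak b_j,N)\qquad\text{for all }j.$$
So the log discrepancies of $E$ for $\mathfrak a$ and $\mathfrak b$ are either equal or both negative. This gives one inequality, and the other follows by symmetry. ∎

The passage from boundedness to the ACC is due to Mustață and Nakamura [MN]. We include the argument in the generality we need.

**Corollary 6.4.** *Fix an lc pair $(X,\Delta)$ and a set $I\subset\mathbb R_{>0}$ satisfying the descending chain condition. The numbers $\operatorname{mld}_Z(X,\Delta,\mathfrak a)$, for all $Z$ and all $\mathfrak a$ with exponents in $I$, satisfy the ascending chain condition. Moreover, Theorem C holds.*

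*Proof.* As before, we may assume that $X$ is klt and $\Delta=0$. A finite minimal log discrepancy computed by a divisor with center $W$ equals $\operatorname{mld}_x-\dim W$ for a general point $x\in W$ [Am]. So it suffices to consider closed points.

Suppose the numbers $\mu_i=\operatorname{mld}_{x_i}(X,\mathfrak a_i^{r_i})\ge0$ increase strictly. Discard the factors that are trivial at $x_i$. The remaining exponents have sum at most $\dim X$. After passing to a subsequence, the vectors $r_i$ therefore have a fixed length, are nondecreasing, and converge to a vector $r$.

By (a), the pair $(X,\mathfrak a_i^r)$ is lc at $x_i$ for $i\gg0$. By Theorem 6.2, its minimal log discrepancy is computed by a divisor $E_i$ for which $a_{E_i}(X)$ and all the orders of the ideals are bounded. It thus takes finitely many values, and we may assume it is a constant $\mu$. Then
$$\mu\le\mu_i\le a_{E_i}(X,\mathfrak a_i^{r_i})\longrightarrow\mu,$$
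which is impossible for a strictly increasing sequence.

For Theorem C, replace $X$ by a small $\mathbb Q$-factorialization, working on a finite affine cover. Then $X$ is klt, and there is an integer $q$ such that $qD$ is Cartier for every Weil divisor $D$ [GKP, Theorem 1.10 and Remark 1.11]. So every boundary with coefficients in $I$ is an $\mathbb R$-ideal with exponents in $\frac1qI$. ∎

## 7. Comments and further questions

The special fiber in Theorem 4.2 cannot be merely log canonical. Consider the family
$$x_1^3+tx_2^3+t^2x_3^3=u.$$
Its fibers with $\operatorname{ord}u\in3\mathbb N$ have integral stable points of weight zero, while the fiber $u=0$ has no stable point at all. This is the phenomenon behind the counterexample of Nakamura and Shibata to precise inversion of adjunction [NS]. It does not affect Theorems A and B, since a fixed lc pair has a crepant model whose underlying variety is klt.

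Proposition 6.1 is uniform in bounded families. Shokurov's conjecture concerns all varieties of a given dimension, and our results do not settle it in that generality. The method suggests an intermediate problem.

**Question 7.1.** For a closed point of a klt variety $X$, can the number $\ell$ in Theorem B be chosen to depend only on $\dim X$ and $I$?

Characteristic zero is used throughout, most essentially in Theorem 2.5 and in the minimal model program. On the other hand, sharp F-purity of pairs is $\mathfrak m$-adically stable [DS, §5.2].

**Question 7.2.** Does Theorem A hold on strongly F-regular varieties in every prime characteristic?
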